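# Amenable normal subgroups of biautomatic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finitely generated subgroup of the amenable radical of a biautomatic group is shown to be virtually abelian. Nothing is assumed about dimension, torsion or rank. The proof follows an invariant mean through the word acceptor of a double centralizer, and ends with Mosher's theorem on central quotients. As an application, a finitely generated amenable normal subgroup of a biautomatic group is virtually central, and the quotient is virtually biautomatic.

Biautomatic groups are often compared with groups acting properly and cocompactly on CAT(0) spaces. In the latter, every amenable subgroup is virtually abelian [AB]. Much less is known about the former. Gersten and Short proved that polycyclic subgroups of biautomatic groups are virtually abelian [GS], and Roman'kov proved that solvable biautomatic groups are virtually abelian [Ro]; see [Re] for a survey. Mosher proved that the quotient of a biautomatic group by a central subgroup is biautomatic [M]. A basic obstacle to going further is that biautomatic groups are not known to be finite dimensional in any sense. It is not even known whether their abelian subgroups are finitely generated [GS, p. 154].

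We get around this obstacle for normal subgroups. Recall that every group $G$ has a largest amenable normal subgroup $R(G)$, its *amenable radical*, and that $R(G)$ contains every amenable subnormal subgroup.

**Theorem A.** *If $G$ is biautomatic, then every finitely generated subgroup of $R(G)$ is virtually abelian.*

Thus no normal solvable or amenable subgroup of a biautomatic group can contain a lamplighter group, a Heisenberg group, or a group of intermediate growth. The special case $G=R(G)$ says that an amenable biautomatic group is virtually abelian.

Our first application carries Mosher's theorem from central kernels to amenable ones. The facts numbered (1)–(4) are recalled in the review below.

**Theorem B.** *Let $N$ be a finitely generated amenable normal subgroup of a biautomatic group $G$. Then a finite index subgroup of $N$ is central in a finite index subgroup of $G$. The group $G/N$ is virtually biautomatic, and in particular automatic.*

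*Proof.* By theorem A, $N$ has a characteristic free abelian subgroup $C$ of finite index. Conjugation by $G$ preserves $C$ and preserves translation numbers, so by (3) each element of $C$ has finitely many conjugates. Hence the centralizer $G_0$ of $C$ has finite index. The group $G_0/C$ is biautomatic by (4), and so is its quotient by the finite normal subgroup $(N\cap G_0)/C$. This quotient has finite index in $G/N$. Automaticity passes to finite index overgroups [E, theorem 4.1.4]. ∎

With a finiteness hypothesis, the whole radical is covered by theorem B.

**Theorem C.** *Let $G$ be biautomatic. Suppose that the finite subgroups of $R(G)$ have bounded order, and that its free abelian subgroups have bounded rank. Then $R(G)$ is finitely generated and virtually abelian. This holds whenever $G$ has finite rational cohomological dimension.*

*Proof.* Write $R=R(G)$, and choose $B\cong\mathbf Z^r$ in $R$ with $r$ maximal. By theorem A, $B$ has finite index in $\langle B,F\rangle$ for every finite $F\subset R$. So the commensurability class of $B$ does not depend on the choice, and $R$ acts on $B\otimes\mathbf Q$. Finitely generated subgroups of $R$ have finite image, and finite subgroups of $GL_r(\mathbf Q)$ have bounded order. Hence the kernel $R_0$ of the action has finite index in $R$. It is normal in $G$.

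For finite $F\subset R_0$, the center of $\langle B,F\rangle$ has finite index. By Schur's theorem, the torsion elements of this group form a finite subgroup with torsion free abelian quotient. Since finite subgroups have bounded order, the torsion elements of $R_0$ form a finite subgroup $T$, and $R_0/T$ is torsion free abelian of rank $r$.

The group $G/T$ is biautomatic, so we may assume $T=1$. Roots are unique in the normal subgroup $R_0$, so an element of $G$ that centralizes $B$ centralizes $R_0$. Thus $R_0$ lies in the center of the centralizer of $B$, which is finitely generated by (2).

For the last assertion, the rank of a free abelian subgroup is at most the rational cohomological dimension. Automatic groups are of type $FP_\infty$ [E, theorem 10.2.6], and a group of type $FP_\infty$ and finite rational cohomological dimension has a bound on the orders of its finite subgroups [K]. ∎

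The amenable radical also governs traces and invariant random subgroups, which gives another application.

**Theorem D.** *An amenable invariant random subgroup of a biautomatic group $G$ is almost surely locally virtually abelian. If $G$ has finite rational cohomological dimension and no nontrivial finite conjugacy class, then $R(G)=1$, and the reduced $C^*$-algebra of $G$ has a unique trace.*

*Proof.* An amenable invariant random subgroup lies almost surely in $R(G)$ [BDL], so theorem A gives the first statement. In the second, theorems C and B show that $R(G)$ has a finite index subgroup whose elements have finite conjugacy classes in $G$. So $R(G)$ is finite, hence trivial. Triviality of the amenable radical is equivalent to uniqueness of the trace [BKKO]. ∎

These results do not settle the question of Gersten and Short. Without the hypothesis of theorem C, we cannot rule out a normal subgroup that is infinite and locally finite, or free abelian of infinite rank. We also prove nothing about amenable subgroups outside the radical.

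### Proof of theorem A

Write $\mathcal C_S$ for the centralizer of a set $S$, and $\mathcal ZG$ for the center of $G$. Theorem A reduces to a case in which the normal subgroup has the smallest possible centralizer.

**Theorem E.** *Let $N$ be an amenable normal subgroup of a biautomatic group $G$. Suppose that $N$ contains a finite set $F$ with $\mathcal C_F=\mathcal ZG$. Then $N$ is finitely generated and virtually abelian.*

*Proof of theorem A.* Let $F\subset R(G)$ be finite. By (2), $\mathcal C_F$ is finitely generated, and its centralizer $\Gamma$ is biautomatic. The group $\Gamma$ contains $F$. An element of $\Gamma$ that commutes with $F$ lies in $\mathcal C_F$, and so commutes with all of $\Gamma$. Thus the centralizer of $F$ in $\Gamma$ is $\mathcal Z\Gamma$. Theorem E applies to the amenable normal subgroup $R(G)\cap\Gamma$ of $\Gamma$, and this subgroup contains $F$. ∎

It remains to prove theorem E.

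### Review of biautomatic groups

Fix a finite generating set for $G$, closed under inversion, with word length $|\cdot|$ and word metric $d(g,h)=|g^{-1}h|$. A word $w$ has length $\ell(w)$ and represents the element $\overline w$.

A biautomatic group has a regular language $L$ containing exactly one word $w_x$ for each $x\in G$, with the following properties [E, theorem 2.5.1 and lemma 2.3.9]. Let $x(t)$ be the element represented by the prefix of $w_x$ of length $t$, or by $w_x$ itself if $t>\ell(w_x)$.

**(1)** There is a constant $K$ such that for all $g,x\in G$ and $t\ge0$,
$$d\bigl(g\,x(t),(gx)(t)\bigr)\le K|g|,\qquad d\bigl(x(t),(xg)(t)\bigr)\le K|g|,\qquad \ell(w_x)\le K(|x|+1).$$

A subgroup $H$ is *rational* if $\{w_x\mid x\in H\}$ is a regular language.

**(2)** Rational subgroups are finitely generated, undistorted and biautomatic [GS, theorems 2.2 and 3.1]. Finite index subgroups are rational, as are intersections of two rational subgroups. The centralizer of a finite set, or of a finitely generated subgroup, is rational [GS, proposition 4.3]. Hence so is the center of such a centralizer.

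The *translation number* $\tau(g)=\lim|g^n|/n$ is invariant under conjugation. It satisfies $\tau(g^n)=|n|\tau(g)$, and $\tau(gh)\le\tau(g)+\tau(h)$ when $g$ and $h$ commute. A finitely generated abelian subgroup $B$ lies in the rational abelian subgroup $\mathcal Z\mathcal C_B$, so it is undistorted. This gives:

**(3)** A finitely generated abelian subgroup has only finitely many elements with $\tau$ below a given bound. In particular $\tau(g)>0$ if $g$ has infinite order.

Finally, we use Mosher's theorem [M, theorem A and its proof].

**(4)** The quotient of a biautomatic group by a central subgroup, or by a finite normal subgroup, is biautomatic.

Let $M$ be a deterministic automaton accepting $L$, with $|M|$ states. We identify a path in $M$ with the word that labels it. A word *leads to* the state $q$ if it labels a path from the start state to $q$. A state is *live* if it lies on an accepted path. Loops always have positive length. By uniqueness of normal forms, a loop at a live state represents an element of infinite order.

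A *component* of $M$ is a maximal set of mutually reachable states. A path that leaves a component never returns to it. A state is *transient* if it lies on no loop, and *cyclic* if its component, with the edges inside it, is a single directed cycle.

The next lemma is a small variant of the Simplicity Lemma of [M] and of [NS, lemma 3.1].

**Loop Lemma.** *Let $u$ be a loop at a live state $q$. Suppose that for every loop $u'$ at $q$, some positive powers of $\overline u$ and $\overline{u'}$ commute. Then $q$ is cyclic.*

*Proof.* Choose an accepted word $vv'$ with $v$ leading to $q$. If $\overline u^{\,a}$ and $\overline{u'}^{\,b}$ commute, then the accepted words $vu^au'^{\,b}v'$ and $vu'^{\,b}u^av'$ represent the same element, so they are equal. Commuting words are powers of a common word. Hence every loop at $q$ is a power of the primitive root of $u$.

Any path from $q$ inside its component extends to a loop at $q$, so it is a prefix of $uuu\cdots$. Therefore each state of the component has exactly one outgoing edge inside the component. ∎

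### Full subgroups

Write $x\sim y$ if $x^k=y^k$ for some $k\ge1$, and let $[x]$ be the equivalence class of $x$. The group $G$ acts on these classes by conjugation. The stabilizer of $[g]$ is
$$V(g)=\bigcup_{k\ge1}\mathcal C_{g^k}.$$

Let $N$ be a normal subgroup of $G$. Call $g\in G$ *$N$-finite* if $N\cap V(g)$ has finite index in $N$, that is, if $[g]$ has finite orbit under $N$. Since $N$ is normal, conjugates of $N$-finite elements are $N$-finite. Call $N$ *full* if every $N$-finite element has a positive power in $\mathcal ZG\cdot N$.

The hypothesis of theorem E is used only through the following lemma.

**Fullness Lemma.** *If the normal subgroup $N$ contains a finite set $F$ with $\mathcal C_F=\mathcal ZG$, then $N$ is full.*

*Proof.* Let $g$ be $N$-finite, and put $N^0=N\cap V(g)$. Conjugation by $g$ preserves $N$ and $N^0$, so it permutes the finitely many cosets $nN^0$. Given $n\in N$, there is therefore an $a\ge1$ with $n^{-1}g^{-a}ng^a\in N^0$. Since $g\in V(g)$, it follows that $n^{-1}g^{-a}n\in V(g)$. Thus $g$ and $n^{-1}gn$ have commuting positive powers. The same applies to any conjugate of $g$.

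Let $[g_1],\dots,[g_r]$ be the distinct classes in the $N$-orbit of $[g]$, where each $g_i$ is an $N$-conjugate of $g$. For sufficiently divisible $k$, the elements $g_1^k,\dots,g_r^k$ commute with each other, and conjugation by each element of $F$ permutes them. Their product $z$ commutes with $F$, so it is central. Since $g_i\equiv g$ modulo $N$, we have $g^{kr}\in zN$. ∎

**Commutation Lemma.** *If $N$ is full, then any two $N$-finite elements have commuting positive powers.*

*Proof.* Let $g$ and $h$ be $N$-finite. Write $g^k=zn$ with $z$ central and $n\in N$. Since $N\cap V(h)$ has finite index in $N$, it contains $n^e$ for some $e\ge1$. Then $g^{ke}=z^en^e\in V(h)$. ∎

We prove theorem E in three steps. Step 1 uses amenability to find loops in $M$ that represent $N$-finite elements. Step 2 shows that if $N$ is full and infinite, such a loop has a power with finite conjugacy class. Step 3 divides out as much virtual center as possible, and applies step 2 to the quotient.

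### Step 1: states charged by an invariant mean

In this step $N$ is any infinite amenable normal subgroup of $G$. The underlying idea is the classical one that an amenable normal subgroup acts trivially on a Furstenberg boundary; see [F]. Here the contraction on the boundary is replaced by pumping a loop of $M$.

An *invariant mean* is a finitely additive probability measure $m$ on all subsets of $G$, with $m(nY)=m(Y)$ for $n\in N$. One exists, because a left invariant mean on $N$ can be viewed as a mean on $G$. Every invariant mean vanishes on finite sets, because $N$ is infinite. Since $N$ is normal, each translate $(gm)(Y)=m(g^{-1}Y)$ is again an invariant mean.

For a word $v$, let
$$X_v=\{x\in G\mid v\text{ is a prefix of }w_x\}.$$
If $v$ and $v'$ lead to the same state, they have the same accepted continuations, so
$$X_{v'}=\overline{v'}\,\overline v^{\,-1}X_v .$$

Call a state $q$ *charged* if $m(X_v)>0$ for some invariant mean $m$ and some word $v$ leading to $q$. Translating $m$, we see that there is then a constant $c>0$ with this property: for every word $v'$ leading to $q$, some invariant mean gives $X_{v'}$ mass $c$. Charged states are live. Every state on a path from the start state to a charged state is charged, because shortening $v$ enlarges $X_v$.

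Some charged state lies on a loop. Indeed, $G$ is the union of a finite set and the finitely many sets $X_v$ with $\ell(v)=|M|$. One of these has positive mass, and the corresponding path repeats a state.

**Recurrence Lemma.** *Let $v$ lead to a charged state $q$, and let $u$ be a loop at $q$. Then $g=\overline v\,\overline u\,\overline v^{\,-1}$ is $N$-finite.*

*Proof.* Let $c$ be the constant for $q$, and fix an integer $r>1/c$. It suffices to show that among any $n_1,\dots,n_r\in N$, two lie in the same left coset of $V(g)$.

Put $Y_k=X_{vu^k}$. For each $k$, some invariant mean gives mass $c$ to each of the sets $n_1Y_k,\dots,n_rY_k$. Hence two of them meet. The same pair $i\ne j$ occurs for infinitely many $k$. Put $n=n_i^{-1}n_j$.

For arbitrarily large $k$ there is now an $x\in Y_k$ with $nx\in Y_k$. For $0\le l\le k$ and $t=\ell(vu^l)$ we have
$$x(t)=(nx)(t)=g^l\overline v .$$
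So (1) gives
$$\bigl|\overline v^{\,-1}g^{-l}\,n\,g^l\,\overline v\bigr|\le K|n| .$$
As $k$ is arbitrarily large, this holds for all $l\ge0$. The conjugates $g^{-l}ng^l$ therefore take finitely many values, and $n$ commutes with a positive power of $g$. ∎

### Step 2: a finite conjugacy class

**Center Lemma.** *If a biautomatic group $G$ has an infinite, full, amenable normal subgroup $N$, then $G$ has an element of infinite order whose centralizer has finite index.*

*Proof.* By the Recurrence Lemma and the Commutation Lemma, any two loops at a charged state represent elements with commuting positive powers. By the Loop Lemma, *every charged state is transient or cyclic*. By step 1, at least one is cyclic.

Let $P$ be a common multiple of the lengths of the simple loops of $M$. Suppose that $v$ leads to a charged cyclic state, and let $u$ be the simple loop there. Put
$$g_v=\overline v\;\overline u^{\,P/\ell(u)}\;\overline v^{\,-1}.$$
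This element is $N$-finite and has infinite order. Let $\mathcal V$ be the set of all the classes $[g_v]$. We show that $\mathcal V$ is finite and $G$-invariant.

*Finiteness.* The path $v$ visits only transient and cyclic states. So it has the form
$$v=v_0u_1^{a_1}v_1\cdots u_p^{a_p}v_p ,$$
where $v_*=v_0v_1\cdots v_p$ repeats no state, each $u_i$ is a simple loop, and $p\le|M|$. Apart from the exponents $a_i$, there are finitely many possibilities for this expression. Put
$$h_i=\overline{v_0\cdots v_{i-1}}\;\;\overline{u_i}\;\;\overline{v_0\cdots v_{i-1}}^{\,-1}.$$
Then $\overline v=h_1^{a_1}\cdots h_p^{a_p}\,\overline{v_*}$. Hence $[g_v]$ is the image of $[g_{v_*}]$ under conjugation by $h_1^{a_1}\cdots h_p^{a_p}$.

Each $h_i$ is $N$-finite, by the Recurrence Lemma. So by the Commutation Lemma, the class of any $N$-finite element has finite orbit under $\langle h_i\rangle$. Applying this to $h_p,\dots,h_1$ in turn, we obtain only finitely many classes as the exponents vary. Thus $\mathcal V$ is finite.

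*Invariance.* Fix $g=g_v$, with $u$ as above, and fix $h\in G$. Take $k$ large, and put $t=\ell(vu^k)$. Choose an invariant mean $m$ with $m(X_{vu^k})>0$. The invariant mean $hm$ gives positive mass to $hX_{vu^k}$. Hence it gives positive mass to $X_w\cap hX_{vu^k}$ for some word $w$ of length $t$.

It follows that $w$ leads to a charged state, and that there is an $x\in X_{vu^k}$ with $hx\in X_w$.

The path $w$ meets at most $|M|$ components. So after time $\ell(v)$ it stays in a single component for a number of consecutive steps that tends to infinity with $k$. This component is a charged cycle. Let the stretch begin at time $s\ge\ell(v)$, and let $v'$ be the prefix of $w$ of length $s$. As long as the time $s+jP$ lies in the stretch, we have
$$x(s+jP)=g^j\,x(s),\qquad (hx)(s+jP)=g_{v'}^{\,j}\,\overline{v'} .$$
By (1), the elements
$$\overline{v'}^{\,-1}\,g_{v'}^{-j}\,h\,g^j\,x(s)$$
all have length at most $K|h|$. This bound does not depend on $k$, so for large $k$ two of them coincide, say for $j<j'$. With $e=j'-j$ this says that $hg^eh^{-1}=g_{v'}^{\,e}$. Thus $[hgh^{-1}]\in\mathcal V$.

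The stabilizer $V(g)$ therefore has finite index in $G$, and so is finitely generated. Each of its generators commutes with a positive power of $g$. Hence a single positive power of $g$ commutes with all of $V(g)$. ∎

### Step 3: dividing out the virtual center

We first bound the amount of center that finite index subgroups can have. The argument is in the spirit of the analysis of abelian groups in [NS].

**Rank Lemma.** *Let $C\cong\mathbf Z^r$ be a subgroup of the biautomatic group $G$, with centralizer of finite index. Then $r\le|M|$.*

*Proof.* By (2), the subgroup $Z=\mathcal Z\mathcal C_C$ is rational. It contains $C$, and each of its elements has centralizer of finite index. Let $M'$ be a deterministic automaton accepting $L'=\{w_x\mid x\in Z\}$. Replacing it by its product with $M$, we may assume that the state of $M'$ to which a word leads determines the state of $M$ to which it leads.

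Suppose that $vuv'\in L'$, and that $u$ traces a loop in $M'$ after $v$. Then $vv'\in L'$ as well, so $\overline v\,\overline u\,\overline v^{\,-1}\in Z$. Hence $\overline u$ commutes with a positive power of every element of $G$. By the Loop Lemma, $v$ leads to a cyclic state of $M$.

Consequently a word of $L'$ spends fewer than $|M'|$ steps in any component of $M$ that is not a cycle. Inside a cycle, a path is determined by its initial state and its length. So a word of $L'$ is determined by a bounded amount of data together with at most $|M|$ lengths. Thus $L'$ has $O(n^{|M|})$ words of length at most $n$.

On the other hand, $C$ has at least $n^r$ elements of word length $O(n)$. By (1), their normal forms have length $O(n)$. Hence $r\le|M|$. ∎

*Proof of theorem E.* By the Fullness Lemma, $N$ is full. By the Rank Lemma, we may choose a subgroup $C\cong\mathbf Z^r$ with $r$ maximal, subject to its centralizer $G_0$ having finite index in $G$. Put
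$$N_0=N\cap G_0,\qquad \hat G=G_0/C ,$$
and let $\hat N$ be the image of $N_0$ in $\hat G$. The group $\hat G$ is biautomatic by (2) and (4), and $\hat N$ is an amenable normal subgroup of it.

We claim that if $x,g\in G_0$ have commuting images in $\hat G$, then they commute. Write $xgx^{-1}=gc$ with $c\in C$. Since $c$ is central in $G_0$, we have $x^jgx^{-j}=gc^j$ for all $j\ge1$. Therefore
$$j\,\tau(c)=\tau(c^j)\le\tau(gc^j)+\tau(g^{-1})=2\tau(g).$$
So $\tau(c)=0$. As $C$ is torsion free, (3) gives $c=1$, proving the claim.

Next, $\hat N$ is full in $\hat G$. For suppose that $g\in G_0$ has $\hat N$-finite image. By the claim, $N_0\cap V(g)$ has finite index in $N_0$, and hence in $N$. So $g^k=zn$ for some $k\ge1$, $z\in\mathcal ZG$ and $n\in N$. Both $g$ and $z$ lie in $G_0$, so $n\in N_0$. Thus the image of $g^k$ lies in $\mathcal Z\hat G\cdot\hat N$.

Suppose that $\hat N$ is infinite. The Center Lemma gives an element of infinite order in $\hat G$ whose centralizer has finite index. Lift it to $g\in G_0$. By the claim, $\mathcal C_g$ has finite index in $G$. Then $\langle C,g\rangle\cong\mathbf Z^{r+1}$ has centralizer of finite index, contrary to the choice of $C$.

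Hence $\hat N$ is finite. It follows that $N\cap C$ has finite index in $N$, so $N$ is finitely generated and virtually abelian. ∎
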